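\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Ber}{{\mathcal B}}
\newcommand{\Wie}{{\mathcal W}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\title{Dispersive estimates in two and three dimensions for potentials of inverse-square size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H=-\Delta+V$ in $\R^n$, $n=2,3$, where $V$ is of inverse-square size at infinity and at finitely many poles. We show that $e^{itH}$ maps $L^1$ to $L^\infty$ with norm $O(|t|^{-n/2})$ on the positive spectral subspace whenever the spectral projections of $H$ obey Bernstein's inequality. The condition is also necessary if the negative spectral subspace is spanned by finitely many bounded functions, and it always holds if $V\ge0$. No smoothness of $V$ is needed in the plane. In $\R^3$ any positive amount suffices, and some is required. For planar potentials with $|V(x)|\les\la x\ra^{-\beta}$, $\beta>2$, the dispersive estimate holds if and only if there is no $p$-wave resonance. Earlier results of this kind required $\beta>3$.
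\end{abstract}

\section{Introduction}

This paper concerns the dispersive estimate
\begin{equation}\label{eq:disp}
\big\|e^{itH}P_+\big\|_{1\to\infty}\le C|t|^{-n/2},\qquad P_+=\one_{(0,\infty)}(H),
\end{equation}
for $H=-\Delta+V$ in $\R^n$, $n=2,3$. We have two aims. One is to reach potentials as large as $|x|^{-2}$ without assuming smallness, symmetry or homogeneity. The other is to replace the usual hypothesis at zero energy by a necessary and sufficient condition.

Let $\Sigma\subset\R^n$ be a nonempty set of at most $J$ points, called poles. Put $\delta(x)=\dist(x,\Sigma)$ and $B_x=B(x,\delta(x)/2)$. A real potential on $\R^2$ is \emph{admissible} if, for some $p>1$ and all $x\notin\Sigma$,
\begin{equation}\label{eq:H2}
\Big(\frac1{|B_x|}\int_{B_x}|V|^p\Big)^{1/p}\le \frac M{\delta(x)^2}.
\end{equation}
A real potential on $\R^3$ is admissible if, for some $s>0$, all $x\notin\Sigma$ and all $|h|\le\delta(x)/4$,
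\begin{equation}\label{eq:H3}
|V(x)|\le \frac M{\delta(x)^2},\qquad
\frac1{|B_x|}\int_{B_x}|V(y+h)-V(y)|\,dy\le \frac{M|h|^s}{\delta(x)^{2+s}}.
\end{equation}
A \emph{realization} of $-\Delta+V$ is a self-adjoint operator $H$ on $L^2(\R^n)$ with two properties. First, every $u\in D(H)$ lies in $H^1_{\rm loc}(\R^n\setminus\Sigma)$ and satisfies $Hu=-\Delta u+Vu$ there. Second, $D(H)$ is preserved by multiplication by any function in $C_c^\infty$ that is constant near each pole. The usual form sums are examples. Define the Bernstein constant
\[
\Ber(H)=\sup_{E>0}\,E^{-n/2}\big\|\one_{[-E,E]\setminus\{0\}}(H)\big\|_{1\to\infty}.
\]

\begin{theorem}\label{thm:main}
Let $n\in\{2,3\}$, let $V$ be admissible, and let $H$ be a realization of $-\Delta+V$.

{\rm(a)} If $\Ber(H)<\infty$, then the spectrum of $H$ in $(0,\infty)$ is purely absolutely continuous and \eqref{eq:disp} holds. The constant depends only on $J$, $M$, the exponent $p$ or $s$, and an upper bound for $\Ber(H)$.

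{\rm(b)} Suppose that the negative spectral subspace of $H$ is spanned by finitely many bounded functions. Then \eqref{eq:disp} implies $\Ber(H)<\infty$.
\end{theorem}

Zero is allowed to be an eigenvalue or a resonance. For $H\ge0$, the theorem says that \eqref{eq:disp} is equivalent to the heat kernel bound $\|e^{-tH}P_+\|_{1\to\infty}\les t^{-n/2}$. If $V\ge0$, the heat kernel is dominated by the free one and $P_+=I$, so there is nothing left to check.

\begin{cor}\label{cor:pos}
Let $V\ge0$ be admissible and let $H$ be the form sum. Then $\|e^{itH}\|_{1\to\infty}\le C|t|^{-n/2}$, where $C$ depends only on $J$, $M$, and $p$ or $s$. This applies, uniformly in the points $x_j$, to every measurable $V$ on $\R^2$ with
\[
0\le V(x)\le\sum_{j=1}^J\frac{a_j}{|x-x_j|^2},\qquad a_j\ge0,
\]
and to $V=\sum_{j=1}^J a_j|x-x_j|^{-2}$ on $\R^3$.
\end{cor}

With slightly more decay, the criterion gives a complete classification in the plane. A \emph{$p$-wave resonance} is a solution of $(-\Delta+V)\psi=0$ that tends to zero at infinity but is not in $L^2(\R^2)$.

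\begin{theorem}\label{thm:plane}
Let $V$ be a real potential on $\R^2$ with $|V(x)|\les\la x\ra^{-\beta}$ for some $\beta>2$. Then $\|e^{itH}P_{ac}(H)\|_{1\to\infty}\les|t|^{-1}$ if and only if $H$ has no $p$-wave resonance.
\end{theorem}

In three dimensions, \eqref{eq:disp} was proved under successively weaker pointwise decay conditions by Journ\'e, Soffer and Sogge~\cite{JSS}, Yajima~\cite{Yaj}, and Goldberg and Schlag~\cite{GS}. Our starting point is the paper of Goldberg~\cite{G1}, which treats $V\in L^{3/2+\eps}\cap L^1$ and suggests that less decay should suffice. This was confirmed for $L^{3/2+\eps}\cap L^{3/2-\eps}$ in \cite{G2}. Beceanu and Goldberg~\cite{BG} reached the closure of the bounded compactly supported functions in the Kato norm $\sup_x\int|V(y)||x-y|^{-1}dy$; small Kato norm had been treated by Rodnianski and Schlag~\cite{RS}. In these results zero is a regular point of the spectrum. The Kato norm of an inverse-square pole or tail is infinite, and the class \eqref{eq:H3} neither contains nor is contained in the Kato class.

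In two dimensions, Schlag~\cite{Sch} proved \eqref{eq:disp} for $\beta>3$ when zero is regular. Erdo\u gan and Green~\cite{EG} allowed an $s$-wave resonance under stronger decay, and obtained a weighted estimate when zero is an eigenvalue but not a resonance. Slower decay was known to suffice away from zero energy \cite{Sch,Mou}.

At inverse-square size, Strichartz estimates hold under positivity and repulsivity conditions~\cite{BPST}, and Duyckaerts~\cite{Duy} proved high-energy resolvent bounds with several poles. Fanelli, Felli, Fontelos and Primo \cite{FFFP1,FFFP2} proved \eqref{eq:disp} for $a|x|^{-2}$, $a\ge0$, in $\R^3$ and for a class of homogeneous potentials in $\R^2$; see \cite{DGZ} for the planar wave operators. These last results rely on exact homogeneity about a single pole.

The decay in Theorem~\ref{thm:main} cannot be weakened, and the second condition in \eqref{eq:H3} cannot be dropped. Both examples below have $V\ge0$, and hence $\Ber(H)<\infty$.

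\begin{prop}\label{prop:sharp}
{\rm(a)} Let $n\in\{2,3\}$ and let $h(r)>0$ tend to infinity as $r\to\infty$. There is a smooth $V\ge0$ with $V+|x||\nabla V|\le h(|x|)\la x\ra^{-2}$ for which \eqref{eq:disp} fails.

{\rm(b)} If $V(x)=(1+\cos|x|^2)/(1+|x|^2)$ on $\R^3$, then $e^{iH}$ is not bounded from $L^1$ to $L^\infty$.
\end{prop}

The proof of Theorem~\ref{thm:main} uses no expansion at zero energy. We rescale each dyadic range of energies to unit size. Far from the poles the potential is then handled by a convergent Born series (Section~\ref{sec:ext}). The rest is treated as a black box, in the spirit of Sj\"ostrand and Zworski~\cite{SZ}. Bernstein's inequality prevents waves from concentrating at the poles, and this gives a resolvent bound uniform over all scales (Section~\ref{sec:pert}). That step is by compactness, so our constants are not explicit. We pass to time decay by operator-valued Wiener inversion, an idea taken from \cite{G2,BG}. A weight in the Wiener algebra supplies the gain needed to sum over scales (Section~\ref{sec:calc}). Theorem~\ref{thm:plane} and Proposition~\ref{prop:sharp} are proved in Section~\ref{sec:ex}.

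\subsection{Reduction to unit energy}

We may assume $p\le\frac65$ in \eqref{eq:H2} and $s\le1$ in \eqref{eq:H3}. When $n=3$ we set $p=2$. Put
\[
\alpha=\frac{n-1}2,\qquad \sigma=\frac1{2p'}\ \ (n=2),\qquad \sigma=\frac s{16}\ \ (n=3).
\]
Until Section~\ref{sec:ex}, implicit constants depend only on the quantities listed in Theorem~\ref{thm:main}(a), which we call the \emph{data}, and on fixed cutoff functions and exponents. Unlabeled norms are $L^2$ norms or $L^2$ operator norms. For $t\ge1$ and $D\ge0$ let
\[
e_t(D)=\min\Big(\frac{1+D}t,\frac t{1+D}\Big)^\sigma.
\]
This function varies slowly:
\begin{equation}\label{eq:slow}
e_t(D)\le e_t(D')(1+|D-D'|)^\sigma.
\end{equation}

\begin{prop}\label{prop:unit}
Suppose $\Ber(H)<\infty$ and let $\varphi\in C_c^\infty((\frac14,4))$. Then $H$ is purely absolutely continuous on $(\frac14,4)$. For $|t|\ge1$ and almost all $x,y$,
\[
\big|[e^{itH}\varphi(H)](x,y)\big|\les|t|^{-n/2}\sum_{v,v'\in\Sigma\cup\{x,y\}}e_{|t|}(|v-v'|).
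\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\varphi$ so that $\sum_{\mu\in2^\Z}\varphi(E/\mu^2)=1$ for $E>0$. We have $\|e^{itH}\varphi(H/\mu^2)\|_{1\to\infty}\les\mu^n$, so the terms with $\mu^2|t|<1$ contribute $O(|t|^{-n/2})$.

A dilation carries $H/\mu^2$ to a realization of $-\Delta+\mu^{-2}V(\cdot/\mu)$, with poles $\mu\Sigma$ and the same data. For $\mu^2|t|\ge1$ it follows that
\[
\big|[e^{itH}\varphi(H/\mu^2)](x,y)\big|\les|t|^{-n/2}\sum_{v,v'\in\Sigma\cup\{x,y\}}e_{\mu^2|t|}(\mu|v-v'|).
\]
The ratio $(1+\mu D)/(\mu^2|t|)$ decreases by a factor of at least two when $\mu$ is doubled. Hence $\sum_\mu e_{\mu^2|t|}(\mu D)\les1$ uniformly in $D$ and $t$. This proves (a).

For (b), let $g(E)=Ee^{-E^2}$. Since $\hat g(0)=0$, the function $|t|^{-n/2}\hat g(t)$ is integrable, and \eqref{eq:disp} gives $\|g(H/E)P_+\|_{1\to\infty}\le C'E^{n/2}$. The $L^1\to L^\infty$ norm is monotone on positive operators, and $\one_{(E/2,E]}(H)\les g(H/E)P_+$. A dyadic sum now bounds $\one_{(0,E]}(H)$. The projection $\one_{[-E,0)}(H)$ vanishes for small $E$ and is uniformly bounded from $L^1$ to $L^\infty$.
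\end{proof}

\subsection{Local estimates}

For $a\in\Z^n$ let $Q_a$ be the unit cube centered at $a$, and let $\one_a$ be its indicator. On $\{\delta\ge1\}$ the potential is uniformly locally in $L^p$, so it is infinitesimally form bounded there. Pairing $Hu$ with $\theta^2u$ gives the Caccioppoli inequality
\begin{equation}\label{eq:cacc}
\|\theta\nabla u\|\les\|\theta Hu\|+\|(|\theta|+|\nabla\theta|)u\|,\qquad u\in D(H),
\end{equation}
for bounded real Lipschitz $\theta$ supported in $\{\delta\ge1\}$. The same holds in $\{\delta\ge r\}$, with a constant depending on $r>0$.

Suppose $\chi\in C_c^\infty$ and $\nabla\chi$ is supported in $\{\delta\ge2\}$. Let $A$ be the unit neighborhood of $\supp\nabla\chi$. By \eqref{eq:cacc}, the commutator $[H,\chi]=-2\nabla\chi\cdot\nabla-\Delta\chi$ satisfies
\begin{equation}\label{eq:comm}
\|[H,\chi]u\|\les(\|\nabla\chi\|_\infty+\|\Delta\chi\|_\infty)\big(\|u\|_{L^2(A)}+\|Hu\|_{L^2(A)}\big).
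\end{equation}

\begin{lemma}\label{lem:off}
For $\psi\in C_c^\infty(\R)$ and every $N$,
\[
\|\one_a(H\pm i)^{-1}\one_b\|+\|\one_a\psi(H)\one_b\|\les\la a-b\ra^{-N}.
\]
\end{lemma}

\begin{proof}
We may assume that $D=|a-b|$ is large. Take $N+J$ disjoint annuli centered at $a$, of width comparable to $D$, inside $\{D/4<|x-a|<D/2\}$. At least $N$ of them contain no pole; number these from the inside out. Let $\chi_j$ pass from $1$ to $0$ in the middle third of the $j$th annulus, and put $\chi_{N+1}=1$.

If $u=(H-z)^{-1}\one_bf$, then $\chi_ju=(H-z)^{-1}[H,\chi_j]u$ for $j\le N$. For $z$ in a bounded set, \eqref{eq:comm} gives $\|\chi_ju\|\les D^{-1}|\Im z|^{-1}\|\chi_{j+1}u\|$. Thus
\[
\|\one_a(H-z)^{-1}\one_b\|\les D^{-N}|\Im z|^{-N-1}.
\]
The bound for $\psi(H)$ follows from the Helffer--Sj\"ostrand formula.
\end{proof}

From here through Section~\ref{sec:calc} we assume $\Ber(H)<\infty$. Let $P_0$ be the projection onto $\ker H$ and let $P^\perp=I-P_0$. Since $n<4$, a dyadic decomposition of the spectrum gives
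\begin{equation}\label{eq:sob}
\|P^\perp u\|_\infty\les\mu^{n/2}\big(\|u\|+\mu^{-2}\|Hu\|\big),\qquad u\in D(H),\ \mu>0.
\end{equation}
Nothing has been assumed about $P_0$. Nevertheless \eqref{eq:sob} controls it away from the diagonal.

\begin{lemma}\label{lem:loc}
Let $r_*=12J+4$, and let $g\in L^2$ be supported in $Q_b$. Then
\begin{equation}\label{eq:P0}
\|P_0g\|_{L^2(|x-b|>r_*)}\les\|g\|_1.
\end{equation}
Moreover, for $\psi\in C_c^\infty((0,\infty))$ and every $N$,
\begin{equation}\label{eq:loc}
\|\one_a\psi(H)g\|\les\la a-b\ra^{-N}\|g\|_1.
\end{equation}
\end{lemma}

\begin{proof}
Choose $1\le r\le12J+1$ so that $\{r<|x-b|<r+12\}$ contains no pole. Let $0\le\theta\le1$ be smooth, equal to $0$ for $|x-b|\le r+2$ and to $1$ for $|x-b|\ge r+3$. Put $h=P_0g$ and $v=\theta^4h\in D(H)$. Then $Hv=[H,\theta^4]h$, and \eqref{eq:cacc} with the cutoff $\theta^3|\nabla\theta|$ gives $\|Hv\|\les\|\theta^2h\|$. Since $\la v,g\ra=0$, it follows from \eqref{eq:sob} that
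\[
\|\theta^2h\|^2=\la P_0v,g\ra=-\la P^\perp v,g\ra\les\|\theta^2h\|\,\|g\|_1.
\]
Thus $\|\theta^2h\|\les\|g\|_1$, which implies \eqref{eq:P0}.

Next let $u=(H-i)^{-1}P^\perp g$. The dual of \eqref{eq:sob} gives $\|u\|\les\|g\|_1$. Let $\chi$ equal $1$ for $|x-b|\le r+6$ and $0$ for $|x-b|\ge r+7$. Then $(H-i)\chi u=g-\chi h+[H,\chi]u$ and $H\chi h=[H,\chi]h$. Therefore
\[
\psi(H)g=\psi(H)(H-i)\,\chi u-\psi(H)\,[H,\chi]u+\psi(H)H^{-1}\,[H,\chi]h.
\]
The functions $\chi u$, $[H,\chi]u$ and $[H,\chi]h$ are supported within a bounded distance of $b$. By \eqref{eq:comm} and the bound on $\theta^2h$, their $L^2$ norms are $O(\|g\|_1)$. Now apply Lemma~\ref{lem:off}.
\end{proof}

\section{Estimates on the exterior resolvent}\label{sec:ext}

Fix a smooth function $0\le\phi\le1$, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Put
\[
\chi^{r}(x)=1-\prod_{v\in\Sigma}\Big(1-\phi\Big(\frac{x-v}r\Big)\Big),\qquad V_r=(\chi^{2r}-\chi^{r})V.
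\]
Thus $\chi^r=1$ where $\delta\le r$, $\chi^r=0$ where $\delta\ge2r$, and $V_r$ is supported in $\{r\le\delta\le4r\}$. For a large dyadic number $L\ge r_*$, to be chosen below, define
\[
V_e=(1-\chi^L)V=\sum_{r\ge L,\ r\ {\rm dyadic}}V_r,\qquad H_e=-\Delta+V_e.
\]
The sum converges in $L^p$, and $H_e$ is the form sum. We write $R_0(z)$, $R_e(z)$ and $R_V(z)$ for the resolvents of $-\Delta$, $H_e$ and $H$.

For an operator-valued function $F(\lambda)=\int e^{i\lambda\rho}\check F(\rho)\,d\rho$, define
\[
N(F)=\sup_{a,b\in\Z^n}\int_\R W(\rho,|a-b|)\,\|\one_a\check F(\rho)\one_b\|_{q'\to q}\,d\rho,
\]
where $q=2p'$ and
\[
W(\rho,D)=(1+|\rho|+D)^\alpha(1+|\rho-D|)^\sigma.
\]
Only the blocks $\one_aF\one_b$ need to be defined. One may think of $\rho$ as the length of a path from $b$ to $a$. The second factor in $W$ penalizes detours. For a potential $U$ put
\[
\|U\|_*=\sup_a\sum_{c\in\Z^n}(1+|a-c|)^{\sigma-\alpha}\|U\|_{L^p(Q_c)}.
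\]

\begin{lemma}\label{lem:prod}
$N(F_1UF_2)\les N(F_1)\|U\|_*N(F_2)$.
\end{lemma}

\begin{proof}
Multiplication by $\one_cU$ maps $L^q$ to $L^{q'}$ with norm at most $\|U\|_{L^p(Q_c)}$. Let $D=|a-b|$, $D_1=|a-c|$ and $D_2=|c-b|$. It suffices to show that
\begin{equation}\label{eq:weight}
W(\rho_1+\rho_2,D)\les W(\rho_1,D_1)W(\rho_2,D_2)\sum_{j=1,2}(1+D_j)^{\sigma-\alpha}.
\end{equation}
Put $T_j=1+|\rho_j|+D_j$. By symmetry assume $T_2\le T_1$. Then
\[
1+|\rho_1+\rho_2|+D\le2T_1,\qquad 1+|\rho_1+\rho_2-D|\le(1+|\rho_1-D_1|)T_2.
\]
So the left side of \eqref{eq:weight} is at most a constant times $W(\rho_1,D_1)T_2^\sigma$. Finally, $T_2^\sigma\le W(\rho_2,D_2)(1+D_2)^{\sigma-\alpha}$.
\end{proof}

Fix $\vartheta\in C_c^\infty((0,\infty))$ equal to $1$ on $[\frac14,4]$. For $0\le\eps\le\frac18$ let
\[
F_0(\lambda)=\vartheta(\lambda)R_0((\lambda+i\eps)^2),
\]
where $\eps=0$ denotes the boundary value from above. All bounds in this section are uniform in $\eps$.

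With $D=|x-y|$, the kernel of $R_0(\zeta^2)$ is $\frac i4H^{(1)}_0(\zeta D)$ if $n=2$ and $e^{i\zeta D}/(4\pi D)$ if $n=3$. Hence the kernel of $F_0$ is $k(D)e^{i\lambda D}$ times a function of $\lambda$ in a bounded subset of $C_c^\infty$. Here $k(D)=D^{-1}$ if $n=3$. If $n=2$, then $k(D)=1-\log D$ for $D\le1$ and $k(D)=D^{-1/2}$ for $D\ge1$. Thus $|\check F_0(\rho)(x,y)|\les k(D)\la\rho-D\ra^{-4}$. Since $k(|x|)\in L^{p'}_{\rm loc}$, Young's inequality gives $N(F_0)\les1$.

\begin{lemma}\label{lem:single}
For large $r$ one has $\|V_r\|_*\les r^\sigma$ and $N(F_0V_rF_0)\les r^{-3\sigma}$.
\end{lemma}

\begin{proof}
If $n=2$, then $(\frac12-\sigma)p'>2$. H\"older's inequality and \eqref{eq:H2} give $\|V_r\|_*\les\|V_r\|_p\les r^{-2/p'}=r^{-4\sigma}$. Both assertions follow.

Let $n=3$. The function $V_r$ is $O(r^{-2})$ and its support meets $O(r^3)$ cubes, so $\|V_r\|_*\les r^\sigma$. Write $V_r=V'+V''$, where $V'$ is a mollification of $V_r$ at scale $r^{1/2}$. By \eqref{eq:H3},
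\[
|V'|+|V''|\les r^{-2},\qquad|\nabla V'|\les r^{-5/2},\qquad\|V''\|_1\les r^{1-s/2}.
\]
By Cauchy--Schwarz, $\|V''\|_*\les r^{1/2+\sigma}\|V''\|_2\les r^{\sigma-s/4}=r^{-3\sigma}$. So Lemma~\ref{lem:prod} disposes of $V''$.

A partition of unity splits $V'$ into boundedly many smooth pieces $U$, each obeying the same bounds and supported in a ball of radius $O(r)$. Fix one piece, and fix $a,b$. If both $a$ and $b$ are at distance at least $r^2$ from this ball, \eqref{eq:weight} bounds the integral in the definition of $N(F_0UF_0)$ by $O(r\cdot r^{2(\sigma-1)})$, which is enough. We may therefore assume that one of them is within distance $r^2$ of the ball.

Let $x\in Q_a$ and $y\in Q_b$, with $D=|x-y|>0$. For $z\in\R^3$ put $r_1=|z-x|$ and $r_2=|z-y|$. We use the spheroidal coordinates $\ell=r_1+r_2$, $\tau=(r_1-r_2)/D$, and the angle $\omega$ about the line through $x$ and $y$. They are orthogonal, and $dz/(r_1r_2)=\frac12\,d\ell\,d\tau\,d\omega$. With $\zeta=\lambda+i\eps$, integration by parts in $\ell\in(D,\infty)$ gives
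\begin{equation}\label{eq:ibp}
\int\frac{e^{i\zeta\ell}\,U}{r_1r_2}\,dz=-\int\frac{e^{i\zeta\ell}-e^{i\zeta D}}{i\zeta}\,\frac{\partial_\ell U}{r_1r_2}\,dz,
\qquad|\partial_\ell U|\le\frac{|\nabla U|}{|\nabla\ell|}.
\end{equation}
We claim that
\begin{equation}\label{eq:seg}
r_1r_2|\nabla\ell|\gtrsim\ell\,\dist(z,[x,y]).
\end{equation}
Let $h$ be the distance from $z$ to the line. Then
\[
|\nabla\ell|^2=\frac{\ell^2-D^2}{r_1r_2},\qquad4r_1r_2\ge\ell^2(1-\tau^2),\qquad4h^2=(\ell^2-D^2)(1-\tau^2),
\]
so $r_1r_2|\nabla\ell|\ge\ell h$. This proves \eqref{eq:seg} unless the point of the segment nearest to $z$ is an endpoint. In that case the triangle $xzy$ has an acute angle at $z$. Then $|\nabla\ell|\ge1$, and $r_1r_2\ge\frac12\ell\min(r_1,r_2)$ gives the claim.

Put $\ell_c=|a-c|+|c-b|$ and $d_c=\dist(c,[a,b])$. On $Q_c$ we have $\ell=\ell_c+O(1)$, and \eqref{eq:seg} yields
\[
\int_{Q_c}\frac{|\partial_\ell U|}{r_1r_2}\,dz\les\frac{(1+D^{-1})\,r^{-5/2}}{(1+\ell_c)(1+d_c)}.
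\]
The functions $\vartheta^2(\lambda)/\zeta$ form a bounded set in $C_c^\infty$. By \eqref{eq:ibp}, the function $F=F_0UF_0$ therefore satisfies
\[
\|\one_a\check F(\rho)\one_b\|_{q'\to q}\les r^{-5/2}\sum_c\frac{\la\rho-\ell_c\ra^{-4}+\la\rho-|a-b|\ra^{-4}}{(1+\ell_c)(1+d_c)},
\]
where the sum is over the cubes meeting $\supp U$. For these cubes $0\le\ell_c-|a-b|\les r^2$, and $\sum_c(1+d_c)^{-1}\les r^2$. Integration against $W(\rho,|a-b|)$ gives $O(r^{2\sigma-1/2})=O(r^{-3\sigma})$.
\end{proof}

\begin{prop}\label{prop:ext}
Let $L$ be sufficiently large in terms of the data. For $0\le\eps\le\frac18$ there is a function $F_e$ with $N(F_e)\les1$, whose blocks $\one_aF_e(\lambda)\one_b$ are norm continuous in $(\lambda,\eps)$, such that $F_e(\lambda)=R_e((\lambda+i\eps)^2)$ for $\frac14\le\lambda\le4$ and $\eps>0$.
\end{prop}

\begin{proof}
Consider a term $F_0V_{r_1}F_0\cdots V_{r_m}F_0$ of the Born series. Group it as
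\[
(F_0V_{r_1}F_0)V_{r_2}(F_0V_{r_3}F_0)\cdots
\]
and apply Lemmas~\ref{lem:prod} and~\ref{lem:single}. Each odd index contributes a factor $Cr_j^{-3\sigma}$ and each even index a factor $Cr_j^\sigma$. The grouping $F_0V_{r_1}(F_0V_{r_2}F_0)\cdots$ reverses these roles. The geometric mean of the two bounds is
\[
N(F_0V_{r_1}F_0\cdots V_{r_m}F_0)\le C^{m+1}\prod_{j=1}^mr_j^{-\sigma}.
\]
If $L$ is large, these terms may be summed, with signs $(-1)^m$, over all $m\ge0$ and all dyadic $r_j\ge L$. Call the sum $F_e$. Its blocks are continuous by uniform convergence.

Let $\frac14\le\lambda\le4$, $\eps>0$ and $z=(\lambda+i\eps)^2$. For compactly supported $f\in L^2$, the series for $u=F_e(\lambda)f$ converges in the norm $\sup_a\|\one_au\|_q$. Since $p\le2$,
\[
\|Uu\|_{H^{-1}}\les\|U\|_p\sup_a\|\one_au\|_q
\]
for any $U\in L^p$. We may therefore apply $R_0(z)V_e$ term by term, obtaining $u=R_0(z)(f-V_eu)\in H^1$. Hence $u=R_e(z)f$.
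\end{proof}

We now fix $L$, and write
\[
\chi=\chi^{4L},\qquad w=(1+\delta)^{-4},\qquad Z=\{(\lambda+i\eps)^2:\tfrac14\le\lambda\le4,\ 0<\eps\le\tfrac18\}.
\]
Proposition~\ref{prop:ext} implies
\begin{equation}\label{eq:Re}
\|\one_aR_e(z)\one_b\|\les\la a-b\ra^{-\alpha},\qquad z\in Z.
\end{equation}
Note that $V_e=V$ on the support of $1-\chi$. By \eqref{eq:cacc}, for $u\in D(H)$ we have $(1-\chi)u\in D(H_e)$ and
\begin{equation}\label{eq:glue}
(H_e-z)(1-\chi)u=(1-\chi)(H-z)u-[H,\chi]u.
\end{equation}

\section{Estimates on the perturbed resolvent}\label{sec:pert}

Two uniqueness statements are needed. The first is a special case of Sawyer's theorem~\cite{Saw}. Let $\Omega\subset\R^n$, $n=2,3$, be open and connected, and let $U\in L^p_{\rm loc}(\Omega)$ with $p>n/2$. If $u\in W^{2,1}_{\rm loc}(\Omega)$ satisfies $|\Delta u|\le|Uu|$ and vanishes on a nonempty open set, then $u=0$.

The second is an exterior variant of the theorems of Kato~\cite{Kato} and of Ionescu and Jerison~\cite{IJ}. We prove it in the form that we use. We write $R_0^+$ for the boundary value of $R_0$ from above.

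\begin{lemma}\label{lem:rellich}
Let $\nu\in L^p_{\rm loc}$ vanish on $B(0,1)$, and suppose that $u=R_0^+(1)\nu$ satisfies $|u(x)|\le C\la x\ra^{-\alpha}$. Assume that $\nu=-Vu$ for large $|x|$, where $V$ satisfies \eqref{eq:H2}, or the first inequality of \eqref{eq:H3}. If $\Im\la u,\nu\ra=0$, then $u$ has compact support.
\end{lemma}

\begin{proof}
Define functions on the unit sphere by $U(r)=r^{n/2-1}u(r\,\cdot)$ and $\Phi(r)=r^{n/2+1}\nu(r\,\cdot)$. Let $U_m$ and $\Phi_m$ be their components of degree $l$, where $m=l+\frac n2-1$. With $H_m=H_m^{(1)}$, separation of variables gives
\begin{equation}\label{eq:modes}
U_m(r)=\frac{i\pi}2\int_1^\infty J_m(\min(r,r'))H_m(\max(r,r'))\Phi_m(r')\,\frac{dr'}{r'}.
\end{equation}
We have $\nu\in L^1\cap L^p$ if $n=2$ and $\nu\in L^{6/5}$ if $n=3$. In either case $\iint k(|x-y|)|\nu(x)\nu(y)|\,dx\,dy<\infty$. For compactly supported $\nu$, formula \eqref{eq:modes} gives
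\[
\Im\la R_0^+(1)\nu,\nu\ra=\frac\pi2\sum_m\Big\|\int_1^\infty J_m(r)\Phi_m(r)\,\frac{dr}r\Big\|^2.
\]
By truncation and Fatou's lemma, our hypothesis forces each of these integrals to vanish. So, for each $r$ and $m$, we are free to subtract $H_m(r)J_m(r')$ from the kernel in \eqref{eq:modes}.

The uniform asymptotics of Bessel functions \cite[Chapter 11]{Olv} give, for $r\ge1$,
\[
|J_m(r)|\les A_m(r)e^{-\phi_m(r)},\qquad|H_m(r)|\les A_m(r)e^{\phi_m(r)},
\]
where
\[
A_m(r)=(|r^2-m^2|+r)^{-1/4},\qquad\phi_m(r)=\int_r^\infty(m^2-t^2)_+^{1/2}\,\frac{dt}t.
\]
Fix $N\ge0$ and $r\ge1$, and make the subtraction exactly when $m^2<r^2+N^2$. In that case the new kernel is supported in $r'>r$, where $0\le\phi_m(r)-\phi_m(r')\le N\log(r'/r)$. In the other case $\phi_m(r')-\phi_m(r)\ge N\log(r/r')$ for $r'<r$, and the exponential factor is at most $1$ for $r'>r$. In both cases the kernel is bounded by
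\[
CA_m(r)A_m(r')(r'/r)^N,
\]
with $C$ independent of $N$.

If $n=3$, let $X=Y=L^2(S^2)$ and $\gamma=\frac14$, and note that $A_m(r)\le r^{-\gamma}$. If $n=2$, let $X=L^\infty(S^1)$, $Y=L^p(S^1)$ and $\gamma=\frac1{2p'}$. By Hausdorff--Young, the $Y\to X$ norm of a Fourier multiplier is then controlled by its $\ell^p$ norm, and $\sum_mA_m(r)^{2p}\les r^{1-p}$. In either dimension we obtain
\[
r^{N+\gamma}\|U(r)\|_X\le C\int_1^\infty(r')^{N-\gamma}\|\Phi(r')\|_Y\,\frac{dr'}{r'}.
\]
For large $r$ the hypothesis on $V$ gives $\|\Phi(r)\|_Y\le\omega(r)\|U(r)\|_X$, where $\int_R^{2R}\omega(r)\,dr/r$ is bounded in $R$. Let $S_N=\sup_{r\ge r_0}r^N\|U(r)\|_X$. If $r_0$ is large enough, independently of $N$, then
\[
S_N\le S_{N+\gamma}\le C_{r_0}r_0^N+\tfrac12S_N.
\]
Since $S_0<\infty$, every $S_N$ is finite, and therefore $S_N\le2C_{r_0}r_0^N$. Letting $N\to\infty$ shows that $U(r)=0$ for $r>r_0$.
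\end{proof}

\begin{prop}\label{prop:lap}
$\sup_{z\in Z}\|wR_V(z)w\|\les1$.
\end{prop}

\begin{proof}
Suppose not. Then there are operators $H_j$ with the same data, points $z_j\in Z$, and functions $u_j\in D(H_j)$ with
\[
(H_j-z_j)u_j=w_jf_j,\qquad\|w_ju_j\|=1,\qquad\|f_j\|\to0.
\]
The subscript $j$ marks all objects associated with $H_j$. Necessarily $\Im z_j\to0$, and we may assume $z_j\to\lambda^2$ with $\frac14\le\lambda\le4$.

\emph{No mass escapes to infinity.} By \eqref{eq:glue}, $\tilde u_j=(1-\chi_j)u_j$ equals $R_{e,j}(z_j)g_j$, where
\[
g_j=(1-\chi_j)w_jf_j-[H_j,\chi_j]u_j.
\]
By \eqref{eq:comm}, $\|g_j/w_j\|\les1$. So \eqref{eq:Re} gives $\|\one_a\tilde u_j\|\les(1+\delta_j(a))^{-\alpha}$. Local elliptic regularity for $H_{e,j}$ improves this to
\begin{equation}\label{eq:decay}
|\tilde u_j(x)|\les(1+\delta_j(x))^{-\alpha}.
\end{equation}

\emph{No mass concentrates at the poles.} The functions $v_j=\chi_ju_j$ and $H_jv_j$ are bounded in $L^2$. By \eqref{eq:sob}, $P_j^\perp v_j$ is bounded in $L^\infty$. Furthermore
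\[
-z_jP_{0,j}v_j=P_{0,j}(\chi_jw_jf_j)+P_{0,j}[H_j,\chi_j]u_j.
\]
The first term tends to zero in $L^2$. The commutator is supported in $\{\delta_j\ge4L\}$, so the dual of \eqref{eq:P0} bounds the second term in $L^\infty(\{\delta_j\le1\})$. Hence $\|u_j\|_{L^2(\delta_j\le r)}\les r^{n/2}+o(1)$ for $r\le1$.

\emph{Passage to the limit.} By the two previous steps there are fixed $0<r_0<r_1$ such that $\|u_j\|_{L^2(r_0\le\delta_j\le r_1)}\ge\frac12$ for large $j$. Translate a suitable pole to the origin, so that the norm of $u_j$ on $\{|x|\le r_1,\ \delta_j\ge r_0\}$ is bounded below. Along a subsequence, each pole either converges or tends to infinity. Let $\Sigma_\infty\ni0$ be the set of limits and let $\Omega=\R^n\setminus\Sigma_\infty$.

We may assume that $\chi_j\to\chi_\infty\in C_c^\infty$ locally with all derivatives, and that $V_j\to V_\infty$ weakly in $L^p_{\rm loc}(\Omega)$. The limit $V_\infty$ is real and obeys the same size bound relative to $\Sigma_\infty$. By \eqref{eq:cacc} we may also assume that $u_j\to u$ weakly in $H^1_{\rm loc}(\Omega)$, hence strongly in $L^{p'}_{\rm loc}(\Omega)$. Then
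\[
u\ne0,\qquad(-\Delta+V_\infty)u=\lambda^2u\quad\text{in }\Omega.
\]

Write $\tilde u_j=R_0(z_j)\nu_j$, with $\nu_j=g_j-V_{e,j}\tilde u_j$. By \eqref{eq:decay}, $\nu_j$ is bounded in $L^p\cap L^{p_0}$, where $p_0=\min(p,\frac65)$. Let $\nu$ be a weak limit. For $f\in C_c^\infty$ we have $R_0(z_j)f\to R_0^+(\lambda^2)f$ in $L^{p_0'}$, by dominated convergence. Consequently
\[
\tilde u:=(1-\chi_\infty)u=R_0^+(\lambda^2)\nu.
\]
In particular, $\nu$ vanishes on $B(0,4L)$ and equals $-V_\infty\tilde u$ outside $\supp\chi_\infty$.

\emph{The limit carries no flux.} Let $\eta\in C_c^\infty$ be real and equal to $1$ near $\supp\chi_\infty$. For large $j$ it is constant near each pole of $H_j$. By self-adjointness,
\[
\la u_j,[-\Delta,\eta]u_j\ra=2i\,\Im\la H_ju_j,\eta u_j\ra=2i\,\Im\la z_ju_j+w_jf_j,\eta u_j\ra\to0.
\]
Since $u=\tilde u$ on $\supp\nabla\eta$, it follows that $2i\,\Im\la\nu,\eta\tilde u\ra=\la\tilde u,[-\Delta,\eta]\tilde u\ra=0$. The product $\nu\overline{\tilde u}$ is real wherever $\eta\ne1$, so $\Im\la\tilde u,\nu\ra=0$.

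Lemma~\ref{lem:rellich}, applied after a dilation, shows that $u$ vanishes near infinity. The set $\Omega$ is connected, so $u=0$ by Sawyer's theorem. This is a contradiction.
\end{proof}

To express $R_V$ in terms of $R_e$, we compare the bounded operators $G=(H-i)^{-1}$ and $G_e=(H_e-i)^{-1}$. This avoids multiplying by the singular potential. By \eqref{eq:glue},
\[
G-G_e=\chi G-G_e\chi-G_e[H,\chi]G.
\]
The support of $\chi$ meets boundedly many cubes, all within a bounded distance of $\Sigma$. Lemma~\ref{lem:off}, which applies to $H_e$ as well, and \eqref{eq:comm} therefore show that
\[
G-G_e=wKw,\qquad\|K\|\les1.
\]
For $z\in Z$ put $\xi=z-i$ and
\[
S(z)=I+\xi R_V(z)=(I-\xi G)^{-1},\qquad S_e(z)=I+\xi R_e(z)=(I-\xi G_e)^{-1}.
\]
Then $S-S_e=\xi S_ewKwS=\xi SwKwS_e$. With $X(z)=\xi KwS_e(z)w$, these identities give
\begin{equation}\label{eq:ident}
(I-X)^{-1}=I+\xi KwSw,\qquad R_V=R_e+S_ew(I-X)^{-1}KwS_e.
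\end{equation}
By Proposition~\ref{prop:lap}, $\|(I-X(z))^{-1}\|\les1$ on $Z$. By Proposition~\ref{prop:ext}, $X$ extends continuously in norm to $\overline Z$, so the inverse exists there and obeys the same bound. Thus $\one_aR_V(z)\one_b$ has continuous boundary values $\one_aR_V^+(\lambda^2)\one_b$ for $\frac14\le\lambda\le4$, given by \eqref{eq:ident}. This proves the absolute continuity asserted in Proposition~\ref{prop:unit}.

\section{Calculations}\label{sec:calc}

In this section $\eps=0$, and we regard $X$ and $S_e$ as functions of $\lambda$. Let $\Wie$ be the algebra of functions $A(\lambda)=\int e^{i\lambda\rho}\check A(\rho)\,d\rho$, with values in the bounded operators on $L^2$, for which $\check A$ is Bochner integrable. For $t\ge1$ put
\[
\|A\|_\Wie=\int\|\check A(\rho)\|\,d\rho,\qquad[A]_t=\int\min(1,|\rho|/t)^2\,\|\check A(\rho)\|\,d\rho.
\]
Since $\min(1,|\rho|/t)$ is subadditive,
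\begin{equation}\label{eq:leib}
[A_1\cdots A_m]_t\le m\sum_{j=1}^m[A_j]_t\prod_{l\ne j}\|A_l\|_\Wie.
\end{equation}
Fix $a,b\in\Z^n$ and let
\[
E_t=t^{-\alpha}\sum_{v,v'\in\Sigma\cup\{a,b\}}e_t(|v-v'|).
\]
Then $t^{-\alpha-\sigma}\le E_t\les t^{-\alpha}$, the lower bound coming from the terms $v=v'$. Call $A$ \emph{good} if $\|A\|_\Wie\les1$ and $[A]_t\les E_t$ for all $t\ge1$, with constants independent of $a$ and $b$. Sums and products of good functions are good. So is a fixed function in $C_c^\infty$ times an operator of norm $O(1)$.

We have $\min(1,y)^2\le y^\alpha\min(y,1/y)^\sigma$ for $y>0$. Taking $y=(1+|\rho|)/t$ and using \eqref{eq:slow} gives
\[
\min(1,|\rho|/t)^2\le t^{-\alpha}e_t(D)\,W(\rho,D).
\]
Hence, by Proposition~\ref{prop:ext},
\[
\|\one_cF_e\one_{c'}\|_\Wie\les1,\qquad[\one_cF_e\one_{c'}]_t\les t^{-\alpha}e_t(|c-c'|)
\]
for all $c,c'\in\Z^n$. Since $\sum_cw(c)(1+\delta(c))^\sigma\les1$, another use of \eqref{eq:slow} shows that
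\begin{equation}\label{eq:good}
\one_aF_e\one_b,\qquad\one_aF_ew,\qquad wF_e\one_b,\qquad wF_ew\qquad\text{are good.}
\end{equation}

\begin{lemma}\label{lem:wiener}
If $\psi\in C_c^\infty((\frac12,2))$, then $\psi(I-X)^{-1}$ is good.
\end{lemma}

\begin{proof}
By \eqref{eq:good}, $X$ agrees on $[\frac14,4]$ with a good function $A$. Fix $\theta\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$. For $\lambda_0\in[\frac12,2]$ and $0<\eta<\frac18$ put
\[
Y(\lambda)=\theta\Big(\frac{\lambda-\lambda_0}\eta\Big)\big(A(\lambda)-A(\lambda_0)\big),\qquad T=(I-X(\lambda_0))^{-1}.
\]
Since $\|\check\theta(\cdot-h)-\check\theta\|_1\les\min(1,|h|)$, we have
\[
\|Y\|_\Wie\les\int\min(1,\eta|\rho|)\,\|\check A(\rho)\|\,d\rho\le\big(\|A\|_\Wie[A]_{1/\eta}\big)^{1/2}\les\eta^{\alpha/2}.
\]
Recall that $\|T\|\les1$. Fix $\eta$, depending only on the data, so that $\|TY\|_\Wie\le\frac12$. Then $TY$ is good, and \eqref{eq:leib} gives $[(TY)^m]_t\les m^22^{-m}E_t$. For $|\lambda-\lambda_0|\le\eta$,
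\[
(I-X(\lambda))^{-1}=T+\sum_{m\ge1}(TY(\lambda))^mT.
\]
A partition of unity with $O(1/\eta)$ terms finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unit}]
By \eqref{eq:ident}, \eqref{eq:good} and Lemma~\ref{lem:wiener}, the function
\[
A(\lambda)=\lambda\varphi(\lambda^2)\one_aR_V^+(\lambda^2)\one_b
\]
is good, and $A=\vartheta A$. For $t\ge1$, the integral $\int e^{\pm it\lambda^2+i\lambda\rho}\vartheta(\lambda)\,d\lambda$ is $O(t^{-1/2})$ by van der Corput's lemma. It is $O(t^{-2})$ when $|\rho|\le ct$, with $c>0$ small, because the phase is then nonstationary. Therefore
\[
\Big\|\int e^{\pm it\lambda^2}A(\lambda)\,d\lambda\Big\|\les t^{-1/2}[A]_t+t^{-2}\|A\|_\Wie\les t^{-1/2}E_t.
\]
The boundary value of $R_V$ from below is treated by taking adjoints. Stone's formula now gives
\begin{equation}\label{eq:L2}
\|\one_ae^{\pm itH}\varphi(H)\one_b\|\les t^{-n/2}\sum_{v,v'\in\Sigma\cup\{a,b\}}e_t(|v-v'|).
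\end{equation}

Choose a real $\psi\in C_c^\infty((0,\infty))$ equal to $1$ on $\supp\varphi$, and insert $\psi(H)$ on both sides of $e^{\pm itH}\varphi(H)$. By \eqref{eq:loc} and its dual,
\[
\|\one_ae^{\pm itH}\varphi(H)\one_b\|_{1\to\infty}\les\sum_{a',b'}\frac{\|\one_{a'}e^{\pm itH}\varphi(H)\one_{b'}\|}{\la a-a'\ra^{4}\la b-b'\ra^{4}}.
\]
By \eqref{eq:slow} this is again bounded by the right side of \eqref{eq:L2}, in which $a$ and $b$ may be replaced by any $x\in Q_a$ and $y\in Q_b$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Zero energy in the plane, and examples}\label{sec:ex}

In this section constants may depend on $V$.

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
The potential is admissible with $\Sigma=\{0\}$. For $\beta>2$ it is classical that $P_+=P_{ac}(H)$, and that the nonpositive spectral subspace is spanned by finitely many bounded eigenfunctions. By Theorem~\ref{thm:main} and \eqref{eq:sob}, the dispersive estimate is therefore equivalent to
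\begin{equation}\label{eq:agmon}
\|P^\perp u\|_\infty\les\mu\|u\|+\mu^{-1}\|Hu\|,\qquad u\in H^2,\ \mu>0.
\end{equation}
Fix $0<\eps<\frac12\min(1,\beta-2)$. Let $G_0(x)=-\frac1{2\pi}\log|x|$, and let $G_\mu(x)=\frac1{2\pi}K_0(\mu|x|)$ be the kernel of $(-\Delta+\mu^2)^{-1}$. We also regard these as functions of $|x|$.

Suppose $H\psi=0$ and $\psi\to0$ at infinity. By Liouville's theorem, $\int V\psi=0$ and $\psi=-G_0*(V\psi)$. If $\psi=O(|x|^{-\kappa})$, Taylor expansion of $G_0$ writes $\psi$ as a finite sum of multipole terms plus $O(|x|^{-\kappa-\eps})$. Iteration yields
\[
\psi(x)=\frac{c\cdot x}{|x|^2}+O(|x|^{-1-\eps}),\qquad c=-\frac1{2\pi}\int xV\psi.
\]
So $\psi\in L^2$ exactly when $c=0$. In that case further iteration gives $\psi=O(|x|^{-2})$. Then $|x|^2V\psi\in L^1$, and $\hat\psi=-|\xi|^{-2}\widehat{V\psi}$ is bounded.

\emph{Necessity.} Let $\psi$ be a $p$-wave resonance. Its product with any element of $\ker H$ is integrable. After subtracting an eigenfunction we may assume that $\psi$ is orthogonal to $\ker H$. Put $u_\mu=\phi(\mu x)\psi$, with $\phi$ as in Section~\ref{sec:ext}. As $\mu\to0$,
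\[
\|u_\mu\|\les|\log\mu|^{1/2},\qquad\|Hu_\mu\|\les\mu^2,\qquad\|P_0u_\mu\|_\infty\to0.
\]
Since $u_\mu\to\psi\ne0$ pointwise, \eqref{eq:agmon} fails.

\emph{Sufficiency.} Assume that there is no $p$-wave resonance. Because $V$ is bounded, \eqref{eq:agmon} holds when $\mu$ is bounded away from zero. If it fails, there are $\mu=\mu_j\to0$ and real $u_j\perp\ker H$ with $\|u_j\|_\infty=1$, such that $g_j=(H+\mu^2)u_j$ satisfies $\|g_j\|=o(\mu)$. Then
\begin{equation}\label{eq:uj}
u_j=h_j-G_\mu*(Vu_j),\qquad h_j=G_\mu*g_j.
\end{equation}
By Sobolev embedding and scaling, $\|h_j\|_\infty\to0$ and $|h_j(x)-h_j(0)|\les(\mu|x|)^\eps$.

Put $c_j=\int Vu_j$. Since $rK_0'(r)$ is bounded, $|G_\mu(x-y)-G_\mu(\la x\ra)|\les\big|\log(|x-y|/\la x\ra)\big|$. Thus, uniformly in $j$,
\begin{equation}\label{eq:mono}
u_j(x)=h_j(x)-c_jG_\mu(\la x\ra)+O(\la x\ra^{-\eps}).
\end{equation}
Taking $x=0$ shows that $c_jG_\mu(1)$ is bounded, and hence $c_j\to0$. Pass to a subsequence so that $c_jG_\mu(1)\to\gamma$ and, by elliptic regularity, $u_j\to u$ locally uniformly. Then $Hu=0$, $\int Vu=0$, and $u\to-\gamma$ at infinity. It follows that $G_0*(Vu)=-\gamma-u$.

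We claim that $\gamma=0$. Up to an additive constant, $G_\mu(x)-G_0(x)=O((\mu|x|)^\eps)$. Hence $G_\mu*(Vu)=-\gamma-u+O(\mu^\eps\la x\ra^\eps)$. Also $\int h_jVu=O(\mu^\eps)$. Integrating \eqref{eq:uj} against $Vu$ therefore gives $\gamma c_j=O(\mu^\eps)$. Multiplying by $G_\mu(1)=O(|\log\mu|)$ and taking limits, we get $\gamma^2=0$.

Now \eqref{eq:mono} shows that $u_j\to u$ uniformly, so $u\ne0$. By hypothesis $u\in\ker H$, and so $\hat u$ is bounded. In particular $\|G_\mu*u\|\les\mu^{-1}$. By \eqref{eq:uj},
\[
0=\la u_j,u\ra=\la g_j,G_\mu*u\ra-\frac1{4\pi^2}\int\frac{\widehat{Vu_j}(\xi)\,\overline{\hat u(\xi)}}{|\xi|^2+\mu^2}\,d\xi.
\]
The first term tends to zero. In the second we have $|\widehat{Vu_j}(\xi)-c_j|\les|\xi|^\eps$ and $c_j\log\mu\to0$, while $Vu_j\to Vu$ in $L^1\cap L^2$. We may therefore pass to the limit in the integral. Since $\widehat{Vu}=-|\xi|^2\hat u$, the result is $0=\|u\|^2$, a contradiction.
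\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}{\rm(a)}]
Let $U\ge0$ be smooth and positive exactly on $\{1<|x|<2\}$. Put
\[
V(x)=\sum_{j\ge1}jr_j^{-2}U(x/r_j),
\]
where $r_{j+1}/r_j\to\infty$ and the $r_j$ are so large that the stated bound holds. If \eqref{eq:disp} holds for $H$, it holds with the same constant for each $H_j=-\Delta+V_j$, where $V_j=r_j^2V(r_j\,\cdot)$.

Let $\psi$ be the normalized Dirichlet ground state of the unit ball, extended by zero, with eigenvalue $E_0$. The functions $u_j=(H_j+1)^{-1}\psi$ satisfy
\[
\|u_j\|_{H^1}^2+\int V_j|u_j|^2=\la\psi,u_j\ra\le1.
\]
Any weak limit $u\in H^1$ vanishes on $\{1<|x|<2\}$. It solves $(-\Delta+1)u=\psi$ on $\{0<|x|<1\}\cup\{|x|>2\}$, since $V_j$ eventually vanishes on each compact subset of that region. A point has zero capacity, so $u=\psi/(1+E_0)$. Moreover $\limsup\|u_j\|_{H^1}^2\le\la\psi,u\ra=\|u\|_{H^1}^2$, so the convergence is strong.

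The spectral measures of $\psi$ for $H_j$ therefore converge weakly to the unit mass at $E_0$. Hence $|\la e^{itH_j}\psi,\psi\ra|\to1$ for every $t$. This contradicts \eqref{eq:disp} when $t$ is large.
\end{proof}

As in the counterexample of Goldberg and Visan~\cite{GV} in higher dimensions, the oscillation of the next potential is matched to the phase of the first Born term.

\begin{proof}[Proof of Proposition~\ref{prop:sharp}{\rm(b)}]
The potential is radial and nonnegative, with $\int_0^\infty V(r)\,dr<\infty$. Reduction to the half-line gives, for $\Re\tau>0$,
\[
2\pi^2e^{-\tau H}(0,0)=\int_0^\infty e^{-\tau\lambda^2}\frac{\lambda^2}{|f(\lambda)|^2}\,d\lambda.
\]
Here $f$ is the Jost function: with $r_0=0$,
\[
f(\lambda)=1+\sum_{m\ge1}\int_{0<r_1<\dots<r_m}\prod_{j=1}^m\frac{e^{2i\lambda(r_j-r_{j-1})}-1}{2i\lambda}\,V(r_j)\,dr_1\cdots dr_m.
\]
For large $\lambda$ it follows that
\[
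\frac{\lambda^2}{|f(\lambda)|^2}=\lambda^2-\lambda\int_0^\infty V(r)\sin(2\lambda r)\,dr+q_2(\lambda)+\frac{q_3(\lambda)}\lambda+O(\lambda^{-2}),
\]
where $q_2$ and $q_3$ are Fourier transforms of finite measures.

Let $\tau=\eps-i$ with $\eps\downarrow0$. A bounded range of $\lambda$ contributes $O(1)$ to the integral, as do the term $\lambda^2$ and the remainder. The terms containing $q_2$ and $q_3$ are $O(1)$ by van der Corput's lemma. The remaining term is a Gaussian integral, equal to $-\frac{\sqrt\pi}2\tau^{-3/2}$ times
\[
\int_0^\infty rV(r)e^{-r^2/\tau}\,dr=\frac12\int_0^\infty\frac{1+\cos v}{1+v}\,e^{-v/\tau}\,dv=\frac14\log\frac1\eps+O(1).
\]
We used here that $1/\tau=i+\eps+O(\eps^2)$. So $e^{-\tau H}(0,0)$ is unbounded as $\eps\to0$.

On the other hand, $e^{-\tau H}(0,0)=\la e^{iH}g_\eps,g_\eps\ra$, where $g_\eps=e^{-\eps H/2}(\cdot,0)$ has $L^1$ norm at most $1$. Thus $e^{iH}$ is not bounded from $L^1$ to $L^\infty$.
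\end{proof}

\end{document}
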